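\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}

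\begin{document}

\title[Cyclic homology, Frobenius and the fixed part]
{Cyclic homology, poles of Frobenius and the theorem of the fixed part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the theorem of the fixed part for the periodic cyclic homology of every algebraic family of smooth and proper dg categories over $\C$. It follows from the semistability of the associated logarithmic Higgs bundles. The base need not be complete and the categories need not come from geometry.
\end{abstract}

\subjclass{14A22, 14D07, 19D55}
\keywords{Dg categories, periodic cyclic homology, Gauss--Manin connection, Higgs bundles, Frobenius structures}

\maketitle
\tableofcontents

\section*{Introduction}

Hodge theory makes two kinds of assertions about an algebraic family of projective manifolds. Some are local: degeneration of the Hodge spectral sequence, transversality, regularity and quasi-unipotence at infinity. Others are global, and the basic one is the theorem of the fixed part of Griffiths, Deligne and Schmid \cite{Gr,De,Sc}: a monodromy invariant class that lies in $F^j$ at one point of the base lies in $F^j$ at every point. The noncommutative Hodge theory proposed by Katzarkov, Kontsevich and Pantev \cite{KKP} leads one to expect both kinds of assertions for families of smooth and proper dg categories.

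To be precise, let $S$ be a smooth connected complex algebraic variety. By a \emph{family} over $S$ we mean a smooth and proper $S$-linear dg category; over an affine open subset it is given by a smooth and proper dg algebra. Its even, or odd, periodic cyclic homology is a vector bundle $H$ on $S$, with a Hodge filtration $F$ and a Gauss--Manin connection
\[ \nabla\colon F^jH\to F^{j-1}H\otimes\Omega^1_S.\]
The local assertions are known. Transversality is due to Getzler \cite{Ge}, degeneration to Kaledin \cite{Ka2} (see also \cite{Ma}), regularity and quasi-unipotence to Petrov, Vaintrob and Vologodsky \cite{PVV}. The global ones are known for admissible subcategories of smooth projective families, where they are inherited from the ambient varieties \cite{Pe}. For a general family no polarization of $H$ is known, and as far as we are aware the theorem of the fixed part has remained open.

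We prove the following two statements, for every family.
\begin{enumerate}
\item If $S$ is a curve and the local monodromies are unipotent, the logarithmic Higgs bundle associated with the canonical extension of $H$ is semistable (Theorem~\ref{thm.semistable}).
\item For every local subsystem $\mathbb{L}$ of $H$, the dimension of $\mathbb{L}_s\cap F^j_s$ does not depend on $s\in S$. In particular the theorem of the fixed part holds (Theorem~\ref{thm.fixed}).
\end{enumerate}
As consequences we obtain the rigidity theorem, the semipositivity of the last Hodge bundle, and the vanishing of the Kodaira--Spencer map of Calabi--Yau families over simply connected varieties. We do not construct a polarization, and we do not prove that the monodromy is semisimple.

The closest earlier work is \cite{PVV}, where the reduction of $H$ modulo a large prime $p$ receives a Fontaine--Laffaille structure over $S$. On a complete curve such a structure gives semistability, because Frobenius multiplies degrees by $p$; this argument belongs to Ogus and Vologodsky \cite{OV}, see also \cite{LSZ}. On an open curve one must know that Frobenius has no poles at infinity. In geometry this comes from semistable reduction. No substitute is known for dg categories, where even smooth compactifications may fail to exist \cite{Ef1}. We show instead that, modulo a fixed power $p^n$, the poles of Frobenius have order $O(p)$. The differential equation satisfied by Frobenius then forces them to disappear.

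The proof occupies three parts. The first bounds the denominators of cyclic cocycles on a smooth and proper algebra. The second constructs Frobenius, by lifting the algebra to the sphere spectrum in the spirit of \cite{Ka2,Ma}, and estimates its poles. The third removes the poles and draws the conclusions.

\medskip
\textbf{General notation.}
Complexes are graded homologically, and tensor products of dg objects are derived. An algebra is \emph{proper} if it is perfect over the base ring, and \emph{smooth} if it is perfect as a bimodule. It is \emph{finite cell} if it is obtained from the base ring by finitely many cell attachments; finite cell algebras are smooth. The variable $u$ has degree $-2$, a hat denotes $p$-adic completion, and $\Sph$ is the sphere spectrum.

\bigskip
\part{Denominators in cyclic homology}

Fix an integer $N\ge1$ and a nonzero polynomial $f\in\Z[t]$, and set
\[ R=\Z[1/N][t,1/f],\qquad P=\Z[1/N][t_0,t_1],\qquad g=t_0^{1+\deg f}f(t_1/t_0).\]
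The degree of polynomials in $P$ will be called \emph{weight}, to distinguish it from the homological degree. A cyclic cocycle on a dg algebra over $R$ has infinitely many components. In this part we show that, in the smooth and proper case, their poles can be made to grow linearly.

\section{Conventions on mixed complexes}

For a weight graded $P$-module $Y$, let $Y_m$ be its part of weight $m$ and let $Y^\circ$ be the part of weight $0$ of $Y[1/g]$. Since $P[1/g]=R[t_0^{\pm1}]$, graded $P[1/g]$-modules are the same as $R$-modules. We also have $Y^\circ=Y\otimes_PR$, where $t_0\mapsto1$ and $t_1\mapsto t$. The resulting map $Y_m\to Y^\circ$ is division by $t_0^m$.

We replace dg algebras by cofibrant models, and write $C(E)$ for the normalized Hochschild complex of $E$ over its base ring, with the operators $b$ and $B$. Thus $C(E)^\circ=C(E^\circ)$ when $E$ is graded over $P$. For a mixed complex $Y$, the groups $HC^-(Y)$ and $HP(Y)$ are the homology of $Y[[u]]$ and $Y((u))$ for the differential $b+uB$. If $Y$ is cofibrant as a complex, morphisms $Y\to Y'$ in the derived category of mixed complexes are homotopy classes of series $a=\sum_{k\ge0}a_ku^k$ of degree $0$ commuting with $b+uB$. We use freely the K\"unneth isomorphism and the Morita functoriality of $C$ \cite{Kel}.

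\begin{definition}
Let $Y,Y'$ be graded $P$-modules without $g$-torsion. An element $y\in Y^\circ$ has \emph{order} $\le k$ if $g^ky\in Y$. An $R$-linear map $a\colon Y^\circ\to Y'^\circ$ has order $\le k$ if its extension $Y[1/g]\to Y'[1/g]$ satisfies $g^ka(Y)\subseteq Y'$. A series $\sum a_ku^k$ of elements, or of maps, is \emph{tame} if there is a constant $c$ such that every $a_k$ has order $\le c(k+1)$.
\end{definition}

Morphisms defined over $P$ are represented by tame series. Sums and compositions of tame series are tame.

\begin{lemma}\label{lem.series}
If $\delta$ is a tame series of endomorphisms with $\delta_0=0$, then every element of $\Z[[\delta]]$ is tame.
\end{lemma}

\begin{proof}
The coefficient of $u^k$ in $\delta^n$ is a sum of terms $\delta_{k_1}\cdots\delta_{k_n}$ with $k_i\ge1$ and $\sum k_i=k$. Each of them has order $\le c(k+n)\le2ck$.
\end{proof}

\section{Homotopy idempotents}

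Let $I=\Z\langle x,h\rangle$ be the free dg ring with $\deg x=0$, $\deg h=1$ and $dh=x^2-x$. Give $x$ length $1$ and $h$ length $2$. The chains of total length $\le\ell$ form a mixed subcomplex $L_\ell\subseteq C(I)$.

\begin{lemma}\label{lem.length}
Every class in $HC^-_0(I)$ is represented by a series $\sum c_ku^k$ with $c_k\in L_{6k+1}$.
\end{lemma}

\begin{proof}
The graded ring associated with the length filtration is $J=\Z\langle x,h\rangle$, with $dh=x^2$. Let $J(\ell)$ be its part of length $\ell$. We claim that $H_d(J(\ell))=0$ for $\ell>3d+1$. For $\ell\geq1$ the subcomplex $xJ(\ell-1)\subseteq J(\ell)$ has quotient $hJ(\ell-2)$. By induction on $d$, this gives $H_d(J(\ell))=xH_d(J(\ell-1))$ for $\ell>3d$. If $\ell>3d+1$ we may use this equality twice, and $x^2$ is a boundary. This proves the claim.

By the K\"unneth formula, the part of length $\ell$ of $J\otimes(J/\Z)[1]^{\otimes n}$ has homology in degrees $\ge(\ell-n-1)/3+n\ge(\ell-1)/3$. Hence $H_d(L_\ell/L_{\ell-1})=0$ for $\ell>3d+1$. It follows that $H_d(L_{3d+1})\to H_d(C(I))$ is surjective and that $H_d(L_{3d+4})\to H_d(C(I))$ is bijective.

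Let $C'\subseteq C(I)$ consist, in degree $d$, of the chains $a\in L_{3d+1}$ such that $ba\in L_{3d-2}$. It is a mixed subcomplex, and $H_d(C')$ is the image of $H_d(L_{3d+1})$ in $H_d(L_{3d+4})$. So $C'\to C(I)$ is a quasiisomorphism, and it induces an isomorphism on $HC^-$.
\end{proof}

\begin{proposition}\label{prop.chern}
Let $E$ be a graded dg algebra over $P$ and $Q$ a perfect $E^\circ$-module. Then $\ch(Q)\in HC_0^-(E^\circ)$ has a tame representative.
\end{proposition}

\begin{proof}
The module $Q$ is a homotopy summand of a finite cell module. Clearing denominators in the attaching maps, one cell at a time, we may write the latter as $W^\circ$, for a graded finite cell $E$-module $W$. The morphism $C(\REnd_E(W))\to C(E)$ is defined over $P$, so we may replace $E$ by $\REnd_E(W)$.

Now $Q$ is the summand of $E^\circ$ cut out by an idempotent of $H_0(E^\circ)$. Choose a morphism $I\to E^\circ$ sending $x$ to a representative of this idempotent. Then $\ch(Q)$ is the image of the Chern character of the summand of $I$ cut out by $[x]$. If the images of $x$ and $h$ have order $\le c$, then $L_\ell$ is mapped to chains of order $\le c\ell$. We conclude by Lemma~\ref{lem.length}.
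\end{proof}

\section{Tame projections}

Let $A$ be a smooth and proper dg algebra over $R$. Assume given an equivalence of mixed complexes $C(A)\simeq V^\circ$, where $V$ is a finite free $P$-module, generated in weight $0$, with $b=B=0$.

\begin{definition}
A \emph{presentation} of $A$ consists of:
\begin{enumerate}
\item a graded finite cell algebra $T=P\langle x_1,\ldots,x_n\rangle$, with generators of positive weight;
\item morphisms $i\colon A\to T^\circ$ and $q\colon T^\circ\to A$, with $qi$ homotopic to the identity;
\item a graded left $T$-module $M$, perfect over $P$, such that $M^\circ$ is $A$ with the module structure given by $q$.
\end{enumerate}
\end{definition}

Retracts are needed here because of a finiteness obstruction of Wall type \cite{Ef2}.

\begin{proposition}\label{prop.tame}
For every presentation, the morphism $q_*\colon C(T)^\circ\to V^\circ$ has a tame representative.
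\end{proposition}

\begin{proof}
Choose arbitrary series $\rho$ and $\iota$ representing $q_*$ and $i_*$. Since $V$ has zero differentials, $\rho\iota=1$.

We first find a tame representative of $\iota\rho$. The diagonal bimodule gives a pairing $\langle\,,\rangle_A\colon C(A)\otimes C(A^\op)\to R$ and a class $\Delta=\ch(A)\in HC^-_0(A^\op\otimes A)$. The morphism $x\mapsto(\langle\,,\rangle_A\otimes1)(x\otimes\Delta)$ is the identity of $C(A)$, since it is induced by the identity functor; this is Shklyarov's duality argument \cite{Sh}.

Put $E=\REnd_T(M)$. As $T$ is smooth and $M$ is perfect over $P$, the module $M$ is perfect over $T$. Therefore $E^\circ=\REnd_{T^\circ}(A)$, and right multiplication gives a morphism $j\colon A^\op\to E^\circ$. The $T\otimes E$-module $M$ gives a pairing
\[ \langle\,,\rangle\colon C(T)\otimes C(E)\to P,\]
defined over $P$, and over $R$ we have $\langle-,j_*-\rangle=\langle q_*-,-\rangle_A$. The class $(j\otimes i)_*\Delta$ is the Chern character of a perfect $(E\otimes T)^\circ$-module. By Proposition~\ref{prop.chern} it has a tame representative $\xi\in(C(E)\otimes C(T))^\circ[[u]]$. Then
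\[ \kappa(x)=(\langle\,,\rangle\otimes1)(x\otimes\xi)\]
is tame and homotopic to $\iota\rho$. Its constant term is a finite sum $\kappa_0=\sum_l\lambda_l(-)\,y_l$, with $y_l\in C(T)^\circ$ and functionals $\lambda_l$ of finite order. Consequently $a\kappa_0$ has finite order for \emph{every} $R$-linear map $a$.

Next we make the constant term idempotent. Write $\kappa_0-\iota_0\rho_0=[b,s]$ and set
\[ \pi=\rho_0\kappa_0,\qquad \kappa'=\kappa^2-[b+uB,s\kappa_0].\]
The maps $\pi$, $s\kappa_0$ and $\iota_0$ have finite order. So $\kappa'$ is tame, it is homotopic to $\iota\rho$, and $\kappa'_0=\iota_0\pi$. Moreover $\pi\iota_0$ is homotopic to the identity of $V^\circ$, hence equal to it. Thus $\delta=\kappa'-\kappa'^2$ is tame, null-homotopic, and has zero constant term. Define
\[ \varepsilon=\kappa'+(2\kappa'-1)\,\frac{(1-4\delta)^{-1/2}-1}{2}.\]
The fraction belongs to $\delta\Z[[\delta]]$. Hence $\varepsilon$ is a chain map homotopic to $\iota\rho$, with constant term $\iota_0\pi$, and it is tame by Lemma~\ref{lem.series}. From $(2\kappa'-1)^2=1-4\delta$ we get $\varepsilon^2=\varepsilon$.

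The endomorphism $\pi\varepsilon\iota_0$ of $V^\circ[[u]]$ has constant term $1$, so it is invertible. The idempotent $\varepsilon'=\varepsilon\iota_0(\pi\varepsilon\iota_0)^{-1}\pi\varepsilon$ satisfies $\varepsilon\varepsilon'=\varepsilon'\varepsilon=\varepsilon'$. Then $\varepsilon-\varepsilon'$ is an idempotent with zero constant term, and therefore vanishes. We obtain
\[ \rho\varepsilon=(\rho\varepsilon\iota_0)(\pi\varepsilon\iota_0)^{-1}\,\pi\varepsilon.\]
The first two factors are endomorphisms of $V^\circ[[u]]$ of degree $0$. They are polynomial in $u$, hence tame. So $\rho\varepsilon$ is a tame chain map homotopic to $\rho$.
\end{proof}

\begin{corollary}\label{cor.linear}
There is a constant $c$ such that, for every $m\ge0$, the morphism $C(T)_m\to C(T)^\circ\to V^\circ$ is represented by a series whose coefficients take values in elements of order $\le c(m+1)$.
\end{corollary}

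\begin{proof}
Let $\sum a_ku^k$ be a tame representative of $q_*$. A chain of weight $m$ involves at most $m$ letters $x_i$, so its degree is $\ge-m\max|\deg x_i|$. The map $a_k$ raises the degree by $2k$ and $V$ is bounded. Hence $a_k$ vanishes on $C(T)_m$ for $k>c'(m+1)$, with $c'$ independent of $m$. Finally, the image of $C(T)_m$ in $C(T)^\circ$ consists of elements of order $\le m$.
\end{proof}

\bigskip
\part{The Frobenius structure}

In this part we attach to a smooth and proper algebra over $\Q[t,1/f]$ a Frobenius operator at almost every prime. All these operators come from a single algebra over the sphere, and this is the source of estimates that are uniform in $p$.

\section{The Gauss--Manin connection}\label{sec.gm}

Let $A$ be a smooth and proper dg algebra over a smooth affine variety $S$ in characteristic $0$. For $\epsilon\in\{0,1\}$ put $H=HP_\epsilon(A)$ and $F^jH=u^jHC^-_{\epsilon+2j}(A)$. We shall use the following results.
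\begin{itemize}
\item The modules $HH_d(A)$ are finite projective and the spectral sequence from $HH_*(A)[u]$ to $HC^-_*(A)$ degenerates \cite{Ka2,Ma}. Thus $F$ is a finite filtration by subbundles, with $\Gr^jH=HH_{\epsilon+2j}(A)$.
\item The Gauss--Manin connection $\nabla$ is flat, commutes with base change, and maps $F^j$ to $F^{j-1}\otimes\Omega_S^1$. Up to sign, $\theta=\Gr\nabla$ is contraction with the Kodaira--Spencer class \cite{Ge}.
\item If $S$ is a complex curve, $\nabla$ has regular singularities and quasi-unipotent local monodromies \cite{PVV}.
\end{itemize}

Now let $A$ be an algebra over $R$. We recall Kaledin's description of $\nabla_t=\nabla_{\partial/\partial t}$; see \cite{Ka1}, and \cite{PVV} for its agreement with Getzler's. The Hochschild complex $\Lambda=C(R/\Z)$ is a commutative algebra with circle action, with homology $R\oplus R\,dt$, and $C(A)=C(A/\Z)\otimes_\Lambda R$. The cofibre of $\Lambda\to R$ is $R[2]$. Tensoring $R\to R[2]$ with $C(A/\Z)$ over $\Lambda$ gives a map $C(A)\to C(A)[2]$, which induces $u\nabla_t$ on $HC^-$.

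We need this in terms of the diagonal. Put
\[ \Gamma=R\otimes_\Lambda R=C(R/\Z[t,t']),\qquad\text{so that}\qquad
C(A/\Z[t,t'])=C(A/\Z)\otimes_\Lambda\Gamma ;\]
here both $t$ and $t'$ act as $t$. The two inclusions of $\Z[t]$ in $\Z[t,t']$ give maps $d^0,d^1\colon R\to\Gamma$ and $d^0,d^1\colon C(A)\to C(A/\Z[t,t'])$. We regard $\Gamma$ as an $R$-algebra through $d^0$.

The homology of $\Gamma$ is a divided power algebra over $R$ on a class of degree $2$. Its divided powers lift to classes $\eta_k\in HC^-_{2k}(\Gamma)$ with $k!\,\eta_k=\eta^k$, where $\eta=\eta_1$. Indeed, $\Gamma$ is a localization of the graded algebra $C(\Z[t]/\Z[t,t'])$, for which $HC^-_{2k}=HH_{2k}$ in weight $k$. Every element of $HC^-(\Gamma)$ is a $u$-adically convergent sum $\sum a_k\eta_k$ with $a_k\in R[u]$.

Since $d^0$ and $d^1$ agree on $\Lambda$, their difference factors through a map $R[2]\to\Gamma$, and this map is an isomorphism on $H_2$. Therefore, after replacing $\Gamma$ by its truncation $\tau_{\le2}\Gamma$, for which $HC^-=R[u,\eta]/(\eta^2)$, we have
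\begin{equation}\label{eq.diagonal}
d^1x=d^0x+u\eta\,d^0(\nabla_tx),\qquad x\in HC^-(A).
\end{equation}
The sign of $\eta$ is chosen so that $t'-t=u\eta$.

\section{Models over the sphere}

A smooth and proper algebra over a commutative ring spectrum is a retract of a finite cell algebra. If the base is a filtered colimit, every smooth and proper algebra over it comes from a smooth and proper algebra at a finite stage. For these two facts see \cite{TV,To} in the dg case and \cite{Lu,Ma} for spectra.

Put $\sR=\Sph[1/N][t,1/f]$ and $\sP=\Sph[1/N][t_0,t_1]$, where polynomial rings are monoid rings. The colimit of the $\sR$, as $N$ varies, is $\Q[t,1/f]$. Hence a smooth and proper dg algebra $A_\Q$ over $\Q[t,1/f]$ comes, for some $N$, from a smooth and proper $\sR$-algebra $\sA$. Put $A=\sA\otimes\Z$.

The ring $\Q[t,1/f]$ is principal, and $A$ and $C(A)$ are perfect over $R$. By degeneration, after enlarging $N$ we may assume that $H_*(A)$ is free over $R$ and that $HC^-(A)$ is free over $R[u]$ on finitely many homogeneous elements $e_i$. This basis gives an equivalence $C(A)\simeq V^\circ$ as in Part 1.

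\begin{lemma}\label{lem.model}
There are a graded $\sP$-algebra $\sT$ and a morphism $\sT^\circ\to\sA$ which, tensored with $\Z$, give the algebra $T$ and the morphism $q$ of a presentation of $A$.
\end{lemma}

\begin{proof}
Write $\sA$ as a retract of a finite cell $\sR$-algebra $\sT'$, and regard $\sT'$ as a graded $\sP[1/g]$-algebra. Choose a finite free graded $P$-module $M$ with $M^\circ\simeq A$ as complexes. Left multiplication on $A$ gives a morphism $\sT'\to\End_P(M)[1/g]$. Form the homotopy fibre product of graded $\sP$-algebras
\[ \sY=\sT'\times_{\End_P(M)[1/g]}\End_P(M).\]
Then $\sY^\circ=\sT'$. It suffices to find a finite cell algebra $\sT$, with cells of positive weight, and a morphism $\sT\to\sY$ such that $\sT^\circ\simeq\sY^\circ$.

Suppose we have $\sT_k\to\sY$ such that $\sT_k^\circ$ is the union of the first $k$ cells of $\sT'$. The next cell is an element of a relative homotopy group of $\sT_k^\circ\to\sY^\circ$. It has the form $\alpha/g^c$, where $c\ge1$ and $\alpha$ is a relative homotopy class of $\sT_k\to\sY$ of weight $c\deg g$. We obtain $\sT_{k+1}\to\sY$ by attaching the cell $\alpha$.
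\end{proof}

\section{Frobenius and its poles}

We recall what we need about topological Hochschild homology, from \cite{NS}, \cite[\S11]{BMS} and \cite[Appendix A]{AMMN}. Let $\Pi$ be a free commutative monoid. For an $\Sph[\Pi]$-algebra $\sY$, the spectrum $\THH(\sY/\Sph[\Pi])$ is cyclotomic. This structure is natural in $(\Pi,\sY)$, is functorial for functors between categories of perfect modules, and is compatible with tensor products. On $\Sph[\Pi]$ the Frobenius raises the variables to the $p$-th power.

Tensoring with $\Z$, with its trivial cyclotomic structure, gives a cyclotomic structure $Y\to Y^{tC_p}$ on $Y=C(\sY\otimes\Z/\Z[\Pi])$. In the graded case this map sends $Y_m$ to $(Y_{pm})^{tC_p}$. For a bounded below complex, the homotopy fixed points of the circle on $Y^{tC_p}$ are the $p$-completion of $Y((u))$ \cite[Lemma II.4.2]{NS}. We then get a multiplicative map
\[ \varphi\colon HC^-(Y)\to\widehat{HP}(Y),\qquad \varphi(u)=pu,\]
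and compatible maps $H_*(Y[u]/u^n)\to H_*(Y((u))/p^n)$. In the graded case the same applies to each $Y_m\to(Y_{pm})^{tC_p}$, provided the pieces of fixed weight are bounded below. For $\sY=\sR$, the map $\varphi$ restricts to the ring homomorphism $\sigma\colon R\to\widehat R$ with $\sigma(t)=t^p$.

We return to $A$ and $H=HP_\epsilon(A)$. If $e_1,\ldots,e_r$ are the basis elements of parity $\epsilon$, of degrees $\epsilon+2w_i$, the elements $h_i=u^{w_i}e_i$ form a basis of $H$. The submodule $F^jH$ is spanned by the $h_i$ with $w_i\ge j$.

\begin{theorem}\label{thm.frobenius}
For every prime $p\nmid N$ there is a $\sigma$-semilinear map $\Phi\colon\widehat H\to\widehat H[1/p]$ with the following properties.
\begin{enumerate}
\item $\Phi(h_i)=p^{w_i}\sum_k\phi_{ki}h_k$, with $(\phi_{ki})\in GL_r(\widehat R)$.
\item $\nabla_t\Phi=pt^{p-1}\Phi\nabla_t$.
\item For every $n$ there is a constant $c_n$, independent of $p$, such that every $\phi_{ki}$ is congruent modulo $p^n$ to an element of $R$ of order $\le c_np$.
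\end{enumerate}
\end{theorem}

\begin{proof}
Extend $\varphi$ to $HP(A)$ by $\varphi(u^{-1})=p^{-1}u^{-1}$, and let $\Phi$ be its part of degree $\epsilon$, extended by continuity. Up to powers of $u$, the $\phi_{ki}$ are the coordinates of $\varphi(e_i)$.

(1) Since $\sA$ is smooth, its diagonal bimodule gives a cyclotomic map from $\sR$ to $\THH(\sA^\op\otimes_\sR\sA/\Sph[t])$. Therefore $\varphi(\Delta)=\Delta$. By the duality used in Proposition~\ref{prop.tame}, $\Delta=\sum e_i'\otimes e_i$ for a basis $e_i'$ of $HC^-(A^\op)$. The equality
\[ \sum\varphi(e'_i)\otimes\varphi(e_i)=\sum e'_i\otimes e_i\]
shows that the $\varphi(e_i)$ form a basis of $\widehat{HP}(A)$ over $\widehat R[u^{\pm1}]$.

(2) The maps $d^0,d^1$ are defined over the sphere, so they commute with $\varphi$. Consider the ring homomorphism
\[ \bar\varphi\colon HC^-(\Gamma)\xrightarrow{\varphi}\widehat{HP}(\Gamma)\to
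\widehat{HP}(\tau_{\le2}\Gamma)=\widehat R[u^{\pm1},\eta]/(\eta^2).\]
Its target is torsion free. From $pu\,\bar\varphi(\eta)=t'^p-t^p=pt^{p-1}u\eta$ we get $\bar\varphi(\eta)=t^{p-1}\eta$, and hence $\bar\varphi(\eta_k)=0$ for $k\ge2$. Multiples of $u^n$ are sent to multiples of $p^n$, so
\[ \bar\varphi\Big(\sum a_k\eta_k\Big)=\varphi(a_0)+\varphi(a_1)t^{p-1}\eta.\]
The elements $d^0e_k$ form a basis of $HC^-(A/\Z[t,t'])$ over $HC^-(\Gamma)$. Express $d^1e_i$ in this basis, apply $\varphi$, and truncate $\Gamma$. By \eqref{eq.diagonal} the result is
\[ \varphi(e_i)+u\eta\,\nabla_t\varphi(e_i)=\varphi(e_i)+t^{p-1}\eta\,\varphi(u\nabla_te_i).\]
This proves (2) on a basis, and the general case follows from the Leibniz rule.

(3) Take $\sT$ as in Lemma~\ref{lem.model} and fix $n$. Since $q_*$ has a section, the class of $e_i$ modulo $u^n$ lifts to a cycle of $C(T)^\circ[u]/u^n$. For some $a$, the product of this cycle with $g^a$ is a cycle $x$ of $C(T)_m[u]/u^n$, where $m=a\deg g$. The image of $x$ in $V^\circ[u]/u^n$ is $f^ae_i$. None of these choices involves $p$.

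The map $C(T)\to C(A)$ is cyclotomic, and the pieces $C(T)_m$ are bounded. Hence $\sigma(f)^a\varphi(e_i)$ is, modulo $p^n$, the image of
\[ \varphi(x)\in H_*\big(C(T)_{pm}((u))/p^n\big).\]
By Corollary~\ref{cor.linear}, its coordinates are congruent to elements of order $\le c(pm+1)$. It remains to divide by $\sigma(f)^a$. We have $\sigma(f)=f^p-pf_1$ with $\deg f_1\le p\deg f$, and so
\[ \sigma(f)^{-1}\equiv\sum_{k<n}p^kf_1^kf^{-p(k+1)}\pmod{p^n}.\]
For fixed $n$ the right side has order $O(p)$.
\end{proof}

Properties (1)--(3) pass to tensor powers of $H$. They also survive a shift of the filtration, if $\Phi$ is multiplied by the corresponding power of $p$.

\bigskip
\part{The Hodge bundles}

Let $X$ be a smooth projective curve and $U=X\setminus D$ a dense open subset. A regular connection $H$ on $U$ with unipotent local monodromies has a unique logarithmic extension $\Hbar$ with nilpotent residues, its \emph{canonical extension}. It has degree $0$, and its formation is exact and commutes with tensor products and finite pullbacks. The Hodge filtration extends uniquely to a filtration of $\Hbar$ by subbundles. Transversality persists, and gives a Higgs field
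\[ \theta\colon\Gr^j\Hbar\to\Gr^{j-1}\Hbar\otimes\Omega^1_X(\log D).\]
Shrinking $U$ changes neither $\Hbar$ nor the class of $\theta$-stable subsheaves.

\section{Extension across the punctures}\label{sec.extension}

In this section $X$ is a geometrically connected curve over a number field $K$, the points of $D$ are rational, and $t\colon U\to\Spec K[t,1/f]$ is \'etale. We denote by $H$ the pullback to $U$ of a tensor power of a module as in Theorem~\ref{thm.frobenius}, and by $r$ its rank. We assume that it has a canonical extension $\Hbar$ over $K$. After a shift, $F^0H=H$ and $F^{w+1}H=0$.

There are infinitely many primes $p$ such that $K$ embeds in $\Q_p$. We consider only these, fix an embedding for each, and take $p$ so large that all the data have good reduction. The map $\sigma$ extends uniquely to a Frobenius lift on the $p$-adic completion of $U$. It also extends to the completed local ring $\Oh$ at the generic point of the special fibre. The map $\Phi$ extends accordingly, and $\Phi(F^j)\subseteq p^jH$.

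The last step of the next proof is an elementary instance of the effective bounds of Christol and Dwork \cite{CD}.

\begin{proposition}\label{prop.extension}
Let $x$ be a section of $F^j\Hbar$ near a point $o\in D$, with $0\le j\le w$, and assume that the rational section $\nabla_tx$ also lies in $F^j$. For large $p$, the reduction of $p^{-j}\Phi(x)$ modulo $p$ is regular at $o$ as a section of $\Hbar$.
\end{proposition}

\begin{proof}
Choose, over $K$, a local coordinate $z$ at $o$ and a local basis $x_1,\ldots,x_r$ of $\Hbar$. For large $p$ the ring $\Oh$ embeds in the $p$-adic completion $\sE$ of $\Z_p((z))$. Let $\tau$ be the Frobenius lift of $\Oh$, and of $\sE$, with $\tau(z)=z^p$. We use the standard Taylor formulas for a change of Frobenius lift \cite[Ch.~17]{Ked}:
\begin{equation}\label{eq.taylor}
\sigma(a)=\sum_{k\ge0}\frac{(\sigma t-\tau t)^k}{k!}\,\tau(\partial_t^ka),\qquad
\Phi_\tau(y)=\sum_{k\ge0}\frac{(\tau t-\sigma t)^k}{k!}\,\Phi(\nabla_t^ky).
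\end{equation}
The second one defines a $\tau$-semilinear map with $\nabla_{z\partial_z}\Phi_\tau=p\,\Phi_\tau\nabla_{z\partial_z}$.

For $k\ge1$ we have $\nabla_t^kx\in F^{j-k+1}$. So the terms of $\Phi_\tau(x)$ with $1\le k<p$ are divisible by $p^{j+1}$. For large $p$ the terms with $k\ge p$ are too, because $k-v_p(k!)\ge k/2$. Hence
\begin{equation}\label{eq.congruence}
\Phi_\tau(x)\equiv\Phi(x)\pmod{p^{j+1}}.
\end{equation}

Call a collection of elements $a_p\in\sE$, indexed by large $p$, \emph{moderate} if for every $n$ there is an integer $c$ such that $a_p\in z^{-cp}\Z_p[[z]]+p^n\sE$ for all large $p$. Moderate collections form a ring. This ring contains $\sigma t=t^p$, and it contains $a$ and $\tau(a)$ for every fixed $a\in K(X)$. By Theorem~\ref{thm.frobenius}(3) it contains the $\phi_{ki}$. Modulo $p^n$, only the terms with $k<2n$ contribute to \eqref{eq.taylor}. The first formula therefore shows that $\sigma(a)$ is moderate for every $a\in K(X)$. The second one then shows that the matrix $\Psi$ of $\Phi_\tau$ in the basis $x_i$ is moderate. Taking $n=2w+1$, we find an integer $c$, independent of $p$, such that
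\[ \Psi=\Psi_1+p^{2w+1}\Psi_2,\qquad \Psi_1\in z^{-cp}M_r(\Z_p[[z]]),\quad\Psi_2\in M_r(\sE).\]
From now on we assume $p>c$.

Let $G\in M_r(\Z_p[[z]])$ be the matrix of $\nabla_{z\partial_z}$, so that $G(0)$ is nilpotent. Consider the operators on $M_r(\sE[1/p])$
\[ \Theta(Y)=z\partial_zY+GY-pY\tau(G),\qquad Q=\prod_{k=1}^{cp}\Big(1+\frac{\Theta}{k}\Big)^{r^2}.\]
We have $\Theta\Psi=0$, hence $Q\Psi=\Psi$. On polar parts $\Theta$ is triangular with respect to the order of the pole, and it acts on the coefficient of $z^{-k}$ as $-k$ plus a nilpotent operator. So $Q\Psi_1$ has no polar part.

We claim that $Q(M_r(\sE))\subseteq p^{-w}M_r(\sE)$. Let $W$ be the matrix whose columns are the coordinates of the $\Phi(h_i)$. By Theorem~\ref{thm.frobenius}(1), the lattice $L=W\,M_r(\sE)$ satisfies
\[ p^wM_r(\sE)\subseteq L\subseteq M_r(\sE).\]
By Theorem~\ref{thm.frobenius}(2), $z\partial_zW+GW\in pL$. Therefore $\Theta(WY)\equiv Wz\partial_zY$ modulo $pL$, for $Y\in M_r(\sE)$. A product of $p$ consecutive factors $z\partial_z+k$ vanishes on $\mathbb{F}_p((z))$, so a product of $p$ consecutive factors $\Theta+k$ maps $L$ to $pL$. Since $c<p$, we have $v_p((cp)!)=c$. Thus $Q$ preserves $L$, and the claim follows.

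The equality $\Psi=Q\Psi_1+p^{2w+1}Q\Psi_2$ now shows that the polar part of $\Psi$ is divisible by $p^{w+1}$. The coordinates of $x$ lie in $\Z_p[[z]]$, so the same holds for the polar part of $\Phi_\tau(x)$. We conclude by \eqref{eq.congruence}.
\end{proof}

\begin{corollary}\label{cor.negative}
A line subbundle $\mathcal{L}\subseteq\Gr^j\Hbar$, defined over $K$ and killed by $\theta$, has degree $\le0$.
\end{corollary}

\begin{proof}
On the reduction of $U$ modulo $p$, the map $p^{-j}\Phi\colon F^jH\to H$ induces a Frobenius semilinear map $\Gr^jH\to H$. Its linearization is injective by Theorem~\ref{thm.frobenius}(1). Restricting to $\mathcal{L}$ we get a nonzero linear map $\mathcal{L}^{\otimes p}\to H$.

At every point of $D$, a local generator of $\mathcal{L}$ lifts to a section $x$ as in Proposition~\ref{prop.extension}. So for large $p$ we obtain a nonzero map $\mathcal{L}^{\otimes p}\to\Hbar$ on the whole reduction of $X$. Over $K$, embed $\Hbar$ as a subbundle in a sum of copies of a line bundle of degree $d$. This embedding persists modulo large primes. Hence $p\deg\mathcal{L}\le d$ for infinitely many $p$.
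\end{proof}

\section{Semistability}

\begin{theorem}\label{thm.semistable}
Let $H$ be the even or odd periodic cyclic homology of a family over a smooth connected complex curve, with unipotent local monodromies. Then $(\Gr\Hbar,\theta)$ is semistable of degree $0$: every $\theta$-stable subsheaf has degree $\le0$.
\end{theorem}

\begin{proof}
Suppose there is a $\theta$-stable subbundle of positive degree. After shrinking the curve, the family is given by a smooth and proper dg algebra $A$ over an affine curve $U\subseteq X$. The curves, the algebra \cite{To}, the filtered logarithmic bundle $\Hbar$ and the subbundle are defined over a smooth finitely generated $\Q$-subalgebra of $\C$. Specialization at a closed point preserves degrees and nilpotence of residues. So we may assume that everything is defined over a number field.

Choose a nonconstant rational function $t$ on $X$. After shrinking $U$, it gives a finite \'etale map $U\to\Spec\Q[t,1/f]$ for some $f$. Then $A$ is smooth and proper over $\Q[t,1/f]$, with periodic cyclic homology $H_0=t_*H$. As a filtered connection, $H$ is a direct summand of $t^*H_0$.

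By \cite{PVV}, the pullback of $H_0$ to a suitable finite cover of $X$ has unipotent local monodromies. Its canonical extension is defined over a number field, by uniqueness. Its Higgs bundle still has a $\theta$-stable subbundle $\mathcal{G}$ of positive degree. After enlarging the number field and the set of punctures, we are in the situation of Section~\ref{sec.extension}, and we write again $H$ for this pullback.

Let $e$ be the rank of $\mathcal{G}$. Since $\theta$ is nilpotent, its trace on $\mathcal{G}$ vanishes. So the line bundle
\[ \det\mathcal{G}\subseteq(\Gr\Hbar)^{\otimes e}=\Gr(\Hbar^{\otimes e})\]
is killed by $\theta$. Some homogeneous component of this inclusion is nonzero. The saturation of its image is a line subbundle of some $\Gr^j(\Hbar^{\otimes e})$, killed by $\theta$ and of degree $\ge\deg\mathcal{G}>0$. This contradicts Corollary~\ref{cor.negative}.
\end{proof}

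\begin{corollary}[Semipositivity]
In the situation of Theorem~\ref{thm.semistable}, the last nonzero step $F^w\Hbar$ of the Hodge filtration is a nef vector bundle.
\end{corollary}

\begin{proof}
Since $\theta$ lowers the grading, every quotient of $F^w\Hbar=\Gr^w\Hbar$ is a quotient Higgs bundle of $\Gr\Hbar$. So it has degree $\ge0$. The same holds after pulling back the family to any finite cover.
\end{proof}

\section{The fixed part}

Let $S$ be a smooth connected complex variety, and $H$ the even or odd periodic cyclic homology of a family over $S$.

\begin{theorem}[Fixed part]\label{thm.fixed}
Let $\mathbb{L}$ be a complex local subsystem of the sheaf of flat analytic sections of $H$. For every $j$, the dimension of $\mathbb{L}_s\cap F^j_s$ is independent of $s\in S$. In particular, a global flat section that lies in $F^j$ at one point lies in $F^j$ everywhere.
\end{theorem}

\begin{proof}
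Any two points of $S$ are joined by a chain of irreducible curves. Normalizing and passing to finite covers, we may assume that $S$ is a curve and that the local monodromies are unipotent. By regularity, the canonical extension of $\mathbb{L}$ is an algebraic subbundle $\mathcal{G}\subseteq\Hbar$, stable under $\nabla$ and of degree $0$.

The intersections of sheaves $\mathcal{G}\cap F^j$ are saturated in $\mathcal{G}$, so they form a filtration by subbundles. The associated graded $\Gr\mathcal{G}$ is a $\theta$-stable subsheaf of $\Gr\Hbar$ of degree $0$. By Theorem~\ref{thm.semistable} its saturation has degree $\le0$, so $\Gr\mathcal{G}$ is already saturated. Thus $\Gr\mathcal{G}\to\Gr\Hbar$ is injective on every fibre. This means that, for every $s$, the fibre of $\mathcal{G}\cap F^j$ at $s$ is $\mathbb{L}_s\cap F^j_s$.

For the last assertion, take the subsystem spanned by the given section.
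\end{proof}

For example, if the Chern character of an object of one fibre is monodromy invariant, then its parallel transport lies in $F^0HP_0$ of every fibre.

\begin{corollary}[Rigidity]
Let $H$ and $H'$ come from two families over $S$. A flat morphism $H\to H'$ that respects the Hodge filtrations at one point respects them at every point.
\end{corollary}

\begin{proof}
On curves, the Higgs bundle of $H\oplus H'$ is a sum of semistable Higgs bundles of degree $0$. So the proof of Theorem~\ref{thm.fixed} applies to the graph $\mathbb{L}\subseteq H\oplus H'$. The morphism respects $F^j$ at $s$ exactly when $\dim(\mathbb{L}_s\cap F^j_s)$ equals the rank of $F^jH$.
\end{proof}

Recall that a smooth algebra $A$ is (weakly) Calabi--Yau of dimension $d$ if some class of $HH_d(A)$ identifies the bimodule dual of $A$ with a shift of $A$. Contraction with this class is then an isomorphism $HH^*(A)\to HH_{d-*}(A)$.

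\begin{corollary}
If the periodic cyclic homology of a family has finite monodromy, for instance if $S$ is simply connected, then the Kodaira--Spencer class acts trivially on Hochschild homology. If moreover the family is locally given by Calabi--Yau algebras, its Kodaira--Spencer map $T_S\to HH^2$ is zero.
\end{corollary}

\begin{proof}
On a finite \'etale cover of $S$, every vector of a fibre extends to a global flat section. By Theorem~\ref{thm.fixed} the Hodge filtration is then flat, so $\theta=0$. For the second assertion, apply $\theta$ to the Calabi--Yau class.
\end{proof}

\end{document}
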